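\documentclass{amsart}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
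\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[A short proof of the splitting theorem]{A short proof of the splitting theorem for Einstein manifolds with cocompact symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Martinez Wagner's theorem that a negative-Einstein manifold with cocompact symmetries is the Riemannian product of a homogeneous manifold and a compact one.
The proof rests on one integral inequality and one elementary fact about nilpotent Lie algebras, and assumes none of the structure theory of Heber, Lauret and B\"ohm--Lafuente.
In particular, it contains a complete proof of the Alekseevskii conjecture.
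\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\mathrm{g})$ be a connected \emph{negative-Einstein} manifold, so that $\ric=\lambda\,\mathrm{g}$ with $\lambda<0$.
One says that $M$ has \emph{cocompact symmetries} if some connected Lie group acts on it properly, isometrically and with compact quotient.
The following theorem was conjectured by B\"ohm and Lafuente \cite{BL25} and proved, in this equivariant form, by Martinez Wagner \cite[Theorem~10.1]{MW26}.

\begin{maintheorem}\label{thm:main}
Let a connected Lie group $\G$ act properly, isometrically and cocompactly on a connected negative-Einstein manifold $M$.
Then $M$ is equivariantly isometric to a Riemannian product $H\times K$, where $K$ is compact and $\G$ acts transitively on $H$ and trivially on $K$.
If the action is effective, then a closed, simply connected, solvable subgroup of $\G$ acts simply transitively on $H$.
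\end{maintheorem}

Thus every orbit is principal and $K=M/\G$. Both factors are Einstein with constant $\lambda$.

The case of unimodular $\G$ was settled in \cite{BL25}.
The proof in \cite{MW26} starts from the structure theory of \cite{BL23}, which in turn uses Lauret's stratification of the variety of Lie brackets \cite{Lau10}.
It then extends Heber's results on Einstein solvmanifolds \cite{Heb98} to free cocompact actions, determines two holonomy groups, confines a harmonic map to a flat, and proves that a quotient of $M$ has non-positive Ricci curvature.
A generalized Iwasawa decomposition and a covering argument give the general case.

Our purpose is to prove Theorem~\ref{thm:main} directly.
We use standard Lie theory, the curvature formulas in \cite{Bes87}, Bochner's formulas, the maximum principle, and the existence of a stationary density for a diffusion on a closed manifold.
The parts of the structure theory that we need are proved here.

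\subsubsection*{The homogeneous case:}

If $\G$ is transitive, then $K$ is a point. We therefore recover the following result of \cite{BL23,BL22}.

\begin{maincorollary}[Alekseevskii conjecture]
A connected homogeneous negative-Einstein manifold admits a simply transitive, simply connected, solvable group of isometries, and so is diffeomorphic to a Euclidean space.
\end{maincorollary}

\subsection{Outline of the proof of Theorem A}

Take a closed cocompact solvable subgroup $\Ss\subseteq\G$ containing the center. It need not be connected or act freely.
Its nilradical $\N$ does act freely, and the abelian group $\Ss/\N$ acts cocompactly on $P:=M/\N$.
Dividing $P$ by a lattice in $\Ss/\N$ gives a closed manifold $Q$, over which we integrate.
There are three steps.

\begin{enumerate}
\item We construct a positive harmonic function $e^{-f}$ on $M$ and a measure $m$ on $Q$ such that
\[
\int_Q\Bigl(|\nabla^2f-E|^2+\ip{E}{T-E}\Bigr)\,dm\leq0,\qquad T:=\Id+\Ric^{\N}+\mathrm{A}^*\mathrm{A},
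\]
for a class of vertical test tensors $E$.
Here $\Ric^{\N}$ is the Ricci endomorphism of the $\N$-orbits and $\mathrm{A}$ is O'Neill's tensor.
A test tensor defined by a filtration of $\fn$ gives $\mathrm{A}=0$.
Then $T$ is itself a test tensor, and this shows that the shape operator $L$ of the $\N$-orbits is divergence-free.

\item Lie's theorem and the divergence theorem now diagonalize $L$.
As a result, each Killing field $\xi$ on $P$ induced by $\Ss$ satisfies $\Ric^P\xi=\nabla u-\xi$ for some function $u$.
One integration by parts shows that $\xi=\nabla u$ and that $\xi$ is parallel.
It follows that $P=\R^d\times K$, and that $L$ vanishes in the directions of $K$.

\item The zero set of an explicit vertical vector field is a horizontal section of $M\to P$.
This lifts the splitting to $M$, and Bochner's theorem identifies the $\G$-orbits.
\end{enumerate}

\subsubsection*{Sources of the ideas:}

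The conclusion of the first step is due to B\"ohm and Lafuente \cite{BL23}, for connected groups with a single orbit type; see also \cite[Theorem~2.2]{BL25}.
Its ingredients are theirs too: a stationary density, the function $|\nabla f|^2$, a weighted volume of the $\N$-orbits, and the scalar curvature of those orbits.
What we add is the inequality above, which replaces their two separate rigidity arguments.
The measure $m$ plays the role of a harmonic measure in the sense of Garnett \cite{Gar83}.
The first test tensor is Lauret's $\beta^+$, and the idea of pairing it with the Einstein equation is his \cite{Lau10}.
We construct it by Kempf's convexity argument \cite{Kem78}, without a stratification.

In the second step, the diagonalization is the easy direction of Corlette's theorem \cite{Cor88}, which says that a flat bundle with a harmonic metric is semisimple.
The one-form $du$ appears in \cite{MW26} as $\omega_A$, where it is used in a maximum principle.
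The passage to a cocompact solvable subgroup follows \cite{BL23,BL25,MW26}, and the final use of Bochner's theorem is adapted from \cite{MW26}.

\subsection{Organization of the article}

Section~\ref{sec:actions} introduces the groups and the curvature formulas.
Sections~\ref{sec:polar}, \ref{sec:base} and~\ref{sec:proof} carry out the three steps.
Appendix~\ref{app:filtration}, which is independent of the rest, constructs the filtration.

\section{Isometric group actions}\label{sec:actions}

From now on $M$ and $\G$ are as in Theorem~\ref{thm:main}.
We scale the metric so that $\ric=-\mathrm{g}$, and we divide $\G$ by the kernel of the action.
Elements of $\fg$ are then identified with Killing fields on $M$.
Let $\Z$ be the center of $\G$.

A Killing field $\xi$ on any Riemannian manifold satisfies $\nabla^*\nabla\xi=\Ric\xi$.
When $\ric=-\mathrm{g}$, this gives $\frac12\Delta|\xi|^2=|\nabla\xi|^2+|\xi|^2$, and hence the following.

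\begin{lemma}[Bochner \cite{Boc46}]\label{lem:bochner}
On a manifold with $\ric=-\mathrm{g}$, a Killing field whose norm attains a maximum is zero.
\end{lemma}

\subsection{A cocompact solvable subgroup}

\begin{prop}\label{prop:groups}
There is a closed solvable subgroup $\Ss\subseteq\G$ which acts cocompactly on $M$ and satisfies $\Ss=\Z\,\Ss^o$.
If $\N$ is the connected nilradical of $\Ss^o$, then:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\N$ is simply connected and acts freely and properly on $M$;
\item $\Ss/\N$ is abelian and contains a discrete subgroup $\Lambda$ acting freely, properly and cocompactly on $P:=M/\N$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a Levi decomposition $\G/\Z=\mathsf{L}\mathsf{R}$, with $\mathsf{R}$ the radical.
The adjoint representation of $\G$ is faithful on $\G/\Z$, so the semisimple group $\mathsf{L}$ is linear and has finite center.
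Hence the factor $\mathsf{K}'$ in an Iwasawa decomposition $\mathsf{L}=\mathsf{K}'\mathsf{A}'\mathsf{N}'$ is compact; see \cite[Proposition~7.9, Theorems~6.31 and~6.46]{Kna02}.
The closure of $\mathsf{A}'\mathsf{N}'\mathsf{R}$ in $\G/\Z$ is therefore a connected, solvable, cocompact subgroup.
Its preimage $\Ss\subseteq\G$ is closed, solvable and cocompact, so it acts cocompactly on $M$.
Since $\Ss/\Z$ is connected, $\Ss=\Z\,\Ss^o$.

(i) The group $\N$ is closed, so it acts properly. It is connected and nilpotent, so $\N=\exp\fn$.
Suppose that $U\in\fn$ and that $\exp U$ fixes a point.
Isotropy groups are compact, so the unipotent map $e^{\ad U}$ preserves an inner product on $\fs$.
It is thus the identity, and $\ad U=0$ on $\fs$.
Then the Killing field $U$ is $\Ss$-invariant, and $U=0$ by Lemma~\ref{lem:bochner}.
This proves freeness.
It also shows that $\exp U=e$ only for $U=0$, so $\N$ coincides with its universal cover.

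(ii) The group $\Ss/\N$ is abelian because $[\fs,\fs]\subseteq\fn$ and $\Ss=\Z\,\Ss^o$.
It acts properly and cocompactly on the connected manifold $P$, so it is compactly generated.
Hence it is isomorphic to $\R^a\times\mathbb{Z}^b\times\mathsf{C}$ with $\mathsf{C}$ compact \cite[Theorem~9.8]{HR79}.
The subgroup $\Lambda:=\mathbb{Z}^a\times\mathbb{Z}^b$ is discrete and cocompact. It acts freely because it is torsion-free.
\end{proof}

We give $P$ and the closed connected manifold $Q:=P/\Lambda$ their quotient metrics.
Functions on $Q$ or $P$ are also regarded as functions on $M$.
Vector fields on $P$ are identified with their horizontal lifts, called \emph{basic} fields.

\subsection{Curvature formulas}

Let $\cV$ and $\cH$ be the vertical and horizontal distributions of $M\to P$.
The letters $X,Y$ denote horizontal vectors, and $\{X_a\}$ is a local orthonormal frame of basic fields.
For vertical $U$, set
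\[
L_XU:=\cV(\nabla_UX),\qquad \mathrm{A}_XU:=\cH(\nabla_XU),\qquad \nabla^{\cV}_XU:=\cV(\nabla_XU).
\]
The shape operator $L_X$ is self-adjoint and the connection $\nabla^{\cV}$ is metric.
The tensor $\mathrm{A}$ vanishes exactly when $\cH$ is integrable, in which case the action is called \emph{polar}.
Define self-adjoint endomorphisms $\tau$ and $\mathrm{A}^*\mathrm{A}$ of $\cV$ by
\[
\tau:=\sum_a\Bigl(\nabla^{\cV}_{X_a}(L_{X_a})-L_{\nabla_{X_a}X_a}\Bigr),\qquad
\ip{\mathrm{A}^*\mathrm{A}\,U}{U}:=\sum_a|\mathrm{A}_{X_a}U|^2.
\]
For self-adjoint endomorphisms we write $\ip{E}{F}=\Tr(EF)$.

Evaluation of Killing fields identifies $\cV_x$ with $\fn$ and induces an inner product $h_x$ on $\fn$.
The orbit $\N\cdot x$ is isometric to $\N$ with the left-invariant metric $h_x$.
For $s\in\Ss$, the isometry $ds:\cV_x\to\cV_{s\cdot x}$ becomes $\Ad(s)$.
If $U\in\fn$ and $X$ is basic, then $[X,U]=0$, and so
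\begin{equation}\label{eq:killing}
\nabla^{\cV}_XU=L_XU,\qquad X(h)=2h(L_X\,\cdot,\cdot).
\end{equation}
Let $\ell:=\frac12\log\det h$, computed in a fixed basis of $\fn$.
This function is $\N$-invariant since $\Ad(\N)$ is unipotent.
We have $X\ell=\Tr L_X$, so $-\nabla\ell$ is the mean curvature vector of the orbits.

The symbols $\nabla^2$ and $\Delta$ always refer to $M$. For a function $u$ on $P$,
\begin{equation}\label{eq:laplace}
\nabla^2u|_{\cV\times\cV}=L_{\nabla u},\qquad \Delta u=\Delta_Pu+\ip{\nabla\ell}{\nabla u}.
\end{equation}
Since $\ric=-\mathrm{g}$, O'Neill's formulas for the Ricci tensor \cite[9.36]{Bes87} read
\begin{align}
\tau+L_{\nabla\ell}&=\Id+\Ric^{\N}+\mathrm{A}^*\mathrm{A}=:T,\label{eq:vertical}\\
\ric^P(X,Y)&=-\ip{X}{Y}+\ip{L_X}{L_Y}+\nabla^2\ell(X,Y)\qquad\text{if }\mathrm{A}=0.\label{eq:horizontal}
\end{align}

Endomorphisms of $\fn$ act on tensors over $\fn$ as derivations, and we denote this action by a dot.
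Let $\mu\in\fn^*\otimes\fn^*\otimes\fn$ be the Lie bracket.
Let $E$ be $h_x$-self-adjoint with eigenvalues $e_i$, and let $\mu_{ij}^k$ be the structure constants in an orthonormal eigenbasis.
The formula for the Ricci curvature of a nilpotent Lie group \cite[7.38]{Bes87} is
\begin{equation}\label{eq:nilricci}
\ip{\Ric^{\N}}{E}=\frac14\sum_{i,j,k}(e_k-e_i-e_j)(\mu_{ij}^k)^2=\frac14\ip{E\cdot\mu}{\mu}.
\end{equation}

\subsection{Norms of constant tensors}

Extend $h_x$ to a Hermitian product on $\fn_{\mathbb{C}}$ and on its tensor spaces.
Let $\fm\subseteq\fn_{\mathbb{C}}$ be an $\Ad(\Ss)$-invariant subspace; a real subspace of $\fn$ is identified with its complexification.
Let $\Pi_\fm$ be the $h$-orthogonal projection onto $\fm$, which is an $\Ss$-equivariant tensor.
Fix a generator $w$ of the top exterior power of $\fm$ and set $\ell_\fm(x):=\log|w|_{h_x}$.
We normalize so that $\ell_{\{0\}}=0$ and $\ell_\fn=\ell$.
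Then
\begin{equation}\label{eq:equivariance}
\ell_\fm(s\cdot x)=\ell_\fm(x)-\log\bigl|\det(\Ad(s)|_\fm)\bigr|\qquad\text{for }s\in\Ss.
\end{equation}
In particular, $\ell_\fm$ is a $\Z$-invariant function on $P$, and its gradient descends to $Q$.
The function $|\mu|^2$ is $\Ss$-invariant, because $\Ad(\Ss)$ fixes $\mu$.

\begin{lemma}\label{lem:norms}
We have
\begin{align}
X\ell_\fm&=\ip{\Pi_\fm}{L_X},&
\Delta_P\ell_\fm&=\ip{\Pi_\fm}{\tau}+2\sum_a|(\Id-\Pi_\fm)L_{X_a}\Pi_\fm|^2,\label{eq:volume}\\
\tfrac18X|\mu|^2&=\ip{\Ric^{\N}}{L_X},&
\tfrac18\Delta_P|\mu|^2&\geq\ip{\Ric^{\N}}{\tau}.\label{eq:bracket}
\end{align}
\end{lemma}

\begin{proof}
Let $w$ be any tensor over $\fn_{\mathbb{C}}$ fixed by $\Ad(\N)$, viewed as a vertical tensor field.
By \eqref{eq:killing}, $\nabla^{\cV}_Xw=L_X\cdot w$.
As $L_X$ acts self-adjointly on tensors, differentiating twice gives
\begin{equation}\label{eq:norm}
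X|w|^2=2\ip{L_X\cdot w}{w},\qquad
\Delta_P|w|^2=2\ip{\tau\cdot w}{w}+4\sum_a|L_{X_a}\cdot w|^2.
\end{equation}
Taking $w=\mu$ and using \eqref{eq:nilricci} proves \eqref{eq:bracket}.

Now let $w$ generate the top exterior power of $\fm$, scaled to have norm one at the point considered.
At that point \eqref{eq:norm} gives
\[
X\ell_\fm=\ip{L_X\cdot w}{w},\qquad
\Delta_P\ell_\fm=\ip{\tau\cdot w}{w}+2\sum_a\bigl(|L_{X_a}\cdot w|^2-\ip{L_{X_a}\cdot w}{w}^2\bigr).
\]
Write $w$ as the wedge product of an orthonormal basis of $\fm$.
For self-adjoint $F$ we find $\ip{F\cdot w}{w}=\ip{\Pi_\fm}{F}$ and $|F\cdot w|^2=\ip{\Pi_\fm}{F}^2+|(\Id-\Pi_\fm)F\Pi_\fm|^2$.
This proves \eqref{eq:volume}.
\end{proof}

\section{The \texorpdfstring{$\N$}{N}-action is polar}\label{sec:polar}

In this section we prove the part of the theory of \cite{BL23} that we need.

\begin{theorem}\label{thm:polar}
We have $\mathrm{A}=0$ and $\tau=0$, the Hessian $\nabla^2\ell$ is positive definite on $\cV$, and
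\begin{equation}\label{eq:ricP}
\ric^P(X,Y)=-\ip{X}{Y}+\ip{L_X}{L_Y}.
\end{equation}
\end{theorem}

\subsection{An integral inequality}\label{subsec:inequality}

There is a smooth function $\rho>0$ on $Q$ with
\[
\dv_Q(\nabla\rho-\rho\nabla\ell)=0.
\]
This holds with any smooth vector field on a closed connected manifold in place of $\nabla\ell$; see \cite[Appendix~A]{BL23}.
Indeed, by the Krein--Rutman theorem the operator on the left has a positive eigenfunction, and integration shows that its eigenvalue is zero.
Set
\[
f:=\ell-\log\rho,\qquad dm:=\rho\,d\mathrm{vol}_Q.
\]
The function $f$ is defined on $P$, its gradient descends to $Q$, and $\dv_P(\rho\nabla f)=0$.
By \eqref{eq:laplace}, every function $u$ on $P$ satisfies $\Delta u=\rho^{-1}\dv_P(\rho\nabla u)+\ip{\nabla f}{\nabla u}$.
Consequently,
\begin{equation}\label{eq:stationary}
\Delta f=|\nabla f|^2,\qquad\text{and}\qquad
\int_Q\ip{\nabla f}{\nabla u}\,dm=\int_Q\Delta u\,dm=0\quad\text{for }u\in C^\infty(Q).
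\end{equation}

\begin{definition}
A \emph{test pair} $(\psi,E)$ consists of a smooth function $\psi$ on $P$ and an $\Ss$-equivariant self-adjoint endomorphism $E$ of $\cV$, such that $\psi-\ell$ is $\Ss$-invariant and
\[
X\psi=\ip{E}{L_X}\quad\text{for all }X,\qquad \Delta_P\psi\geq\ip{E}{\tau}.
\]
\end{definition}

We extend endomorphisms of $\cV$ by zero on $\cH$.

\begin{prop}\label{prop:inequality}
Every test pair $(\psi,E)$ satisfies
\[
\int_Q\Bigl(|\nabla^2f-E|^2+\ip{E}{T-E}\Bigr)\,dm\leq0.
\]
\end{prop}

\begin{proof}
All integrands below are invariant under the preimage of $\Lambda$ in $\Ss$, so they are functions on $Q$.
Put $\eta:=\int_Q|\nabla f|^2\,dm$.
Bochner's formula on $M$ is
\[
\tfrac12\Delta|\nabla f|^2=|\nabla^2f|^2+\ip{\nabla f}{\nabla\Delta f}-|\nabla f|^2.
\]
Applying \eqref{eq:stationary} to $u=|\nabla f|^2=\Delta f$, we get $\int_Q|\nabla^2f|^2\,dm=\eta$.

By \eqref{eq:laplace}, $\ip{\nabla^2f}{E}=\ip{L_{\nabla f}}{E}=\ip{\nabla f}{\nabla\psi}$.
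Since $\psi-f$ is a function on $Q$, \eqref{eq:stationary} gives
\[
\int_Q\ip{\nabla^2f}{E}\,dm=\eta,\qquad \int_Q\Delta\psi\,dm=\int_Q\Delta f\,dm=\eta.
\]
Expanding the square, we obtain
\[
\int_Q|\nabla^2f-E|^2\,dm=\eta-2\eta+\int_Q|E|^2\,dm=\int_Q\bigl(|E|^2-\Delta\psi\bigr)\,dm.
\]
Finally, $\Delta\psi\geq\ip{E}{\tau+L_{\nabla\ell}}=\ip{E}{T}$ by \eqref{eq:laplace} and \eqref{eq:vertical}.
\end{proof}

\subsection{Two test pairs}

\begin{proof}[Proof of Theorem~\ref{thm:polar}]
Let $(\fn^r)_{r\in\R}$ be the filtration of Proposition~\ref{prop:filtration}, with weights $e_i>0$.
Its terms are $\Ad(\Ss)$-invariant, so we may define
\[
\psi:=\int_0^\infty\ell_{\fn^r}\,dr,\qquad E:=\int_0^\infty\Pi_{\fn^r}\,dr.
\]
These integrals are finite sums with positive coefficients.
The function $\psi-\ell$ is $\Ss$-invariant by \eqref{eq:equivariance} and Proposition~\ref{prop:filtration}\,(iii).
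By \eqref{eq:volume}, $(\psi,E)$ is a test pair.

In an $h_x$-orthonormal basis adapted to the filtration, $E$ is diagonal with entries $e_i$, and $\mu_{ij}^k=0$ unless $e_k\geq e_i+e_j$.
Hence $\ip{E}{\Ric^{\N}}\geq0$ by \eqref{eq:nilricci}.
Also $\Tr E=|E|^2$ by Proposition~\ref{prop:filtration}\,(ii).
Therefore
\[
\ip{E}{T-E}=\ip{E}{\Ric^{\N}}+\ip{E}{\mathrm{A}^*\mathrm{A}}\geq\ip{E}{\mathrm{A}^*\mathrm{A}}\geq0.
\]
As $E$ is positive definite on $\cV$, Proposition~\ref{prop:inequality} forces $\mathrm{A}=0$ and $\nabla^2f=E$.

Now $T=\Id+\Ric^{\N}$, so $(\ell+\frac18|\mu|^2,\,T)$ is a test pair by Lemma~\ref{lem:norms}.
Proposition~\ref{prop:inequality} gives $\nabla^2f=T$.
Taking traces and using \eqref{eq:vertical}, \eqref{eq:volume} and \eqref{eq:laplace},
\[
\Delta f=\Tr\tau+\Tr L_{\nabla\ell}=\Delta_P\ell+|\nabla\ell|^2=\Delta\ell.
\]
Thus $\Delta\log\rho=0$. Since $\rho$ attains a maximum, it is constant, and
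\[
\nabla^2\ell=\nabla^2f=E=T.
\]
In particular, $\nabla^2\ell$ is positive definite on $\cV$.
The vertical part of this identity is $L_{\nabla\ell}=T$, so $\tau=0$ by \eqref{eq:vertical}.
The horizontal part is $\nabla^2\ell(X,Y)=0$, so \eqref{eq:horizontal} becomes \eqref{eq:ricP}.
\end{proof}

\section{The quotient \texorpdfstring{$M/\N$}{M/N} splits}\label{sec:base}

Let $\fa$ be the vector space of Killing fields on $P$ induced by $\fs$.
Since $\Ss/\N$ is abelian, these fields commute and descend to $Q$.

\begin{theorem}\label{thm:base}
Every $\xi\in\fa$ is parallel, and is the gradient of a $\Z$-invariant function on $P$.
Moreover, $\nabla\ell\in\fa$, and $L_X=0$ whenever $X$ is orthogonal to $\fa$.
\end{theorem}

We first diagonalize the shape operators. Let $n:=\dim\fn$.

\begin{lemma}\label{lem:diagonal}
There are $\Z$-invariant functions $u_1,\dots,u_n$ on $P$, which $\Ss$ changes only by additive constants, such that
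\[
\Delta_Pu_j=0,\qquad \ell=\sum_ju_j,\qquad \ip{L_X}{L_Y}=\sum_j(Xu_j)(Yu_j).
\]
\end{lemma}

\begin{proof}
By Lie's theorem, $\Ad(\Ss)=\Ad(\Ss^o)$ preserves a complete flag $0=\fm_0\subset\dots\subset\fm_n=\fn_{\mathbb{C}}$.
Since $\tau=0$, \eqref{eq:volume} reads
\[
\Delta_P\ell_{\fm_j}=2\sum_a|(\Id-\Pi_{\fm_j})L_{X_a}\Pi_{\fm_j}|^2.
\]
The left side is the divergence of a vector field on $Q$, so both sides vanish.
Thus every $L_X$ preserves the flag.
Being self-adjoint, it preserves the orthogonal lines $\fm_j\cap\fm_{j-1}^\perp$.
By \eqref{eq:volume}, its eigenvalue on the $j$-th line is $Xu_j$, where $u_j:=\ell_{\fm_j}-\ell_{\fm_{j-1}}$.
The behavior of $u_j$ under $\Ss$ and $\Z$ follows from \eqref{eq:equivariance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Let $\xi\in\fa$. Each derivative $\xi u_j$ is constant, so
\[
u_\xi:=\sum_j(\xi u_j)\,u_j
\]
is a $\Z$-invariant harmonic function on $P$ whose gradient descends to $Q$.
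By \eqref{eq:ricP} and Lemma~\ref{lem:diagonal},
\[
(\nabla^P)^*\nabla^P\xi=\Ric^P\xi=\nabla u_\xi-\xi.
\]
Pair this with $\nabla u_\xi-\xi$ and integrate over $Q$.
The tensor $\nabla^P\xi$ is skew-symmetric, hence orthogonal to the Hessian of $u_\xi$, and we get
\[
\int_Q|\nabla u_\xi-\xi|^2=\int_Q\ip{\nabla^P\xi}{\nabla^P\nabla u_\xi-\nabla^P\xi}=-\int_Q|\nabla^P\xi|^2.
\]
Therefore $\xi=\nabla u_\xi$, and $\xi$ is parallel.

We can now choose a pointwise orthonormal basis $\xi_1,\dots,\xi_d$ of $\fa$.
For each $j$, the function $u_j-\sum_i(\xi_iu_j)\,u_{\xi_i}$ is harmonic on $P$, annihilated by $\fa$ and $\Z$-invariant.
It is thus invariant under $\Ss=\Z\,\Ss^o$, so it descends to $Q$ and is constant.
Hence $\nabla u_j\in\fa$ for all $j$.
The remaining claims follow from Lemma~\ref{lem:diagonal}.
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

To lift the splitting from $P$ to $M$, we need a global horizontal section.

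\begin{lemma}\label{lem:section}
The bundle $M\to P$ has a smooth $\Z$-equivariant horizontal section $\sigma$.
\end{lemma}

\begin{proof}
Fix $o\in M$.
Since $\nabla\ell\in\fa$, there is a Killing field $\xi\in\fs$ for which $W:=\nabla\ell-\xi$ is vertical.
After adding an element of $\fn$ to $\xi$, we have $W_o=0$.

Let $X$ be basic. Then $[X,W]$ is vertical, because $W$ is.
It is also horizontal, because $\cH$ is integrable and is preserved by the flow of $\xi$.
So $[X,W]=0$, and $W$ vanishes along the horizontal leaf $\Sigma$ through $o$.
By horizontal lifting of paths, $\Sigma$ meets every $\N$-orbit.

On the other hand, let $\gamma$ be a nonconstant geodesic of an $\N$-orbit, for the induced metric.
As $W$ is tangent to the orbit and $\xi$ is Killing, Theorem~\ref{thm:polar} gives
\[
\ip{W}{\gamma'}'=\ip{\nabla_{\gamma'}W}{\gamma'}=\nabla^2\ell(\gamma',\gamma')>0.
\]
The orbits are complete and connected, so each contains at most one zero of $W$.

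It follows that $\Sigma$ is the zero set of $W$ and that the local isometry $\Sigma\to P$ is bijective.
Let $\sigma$ be its inverse.
The group $\Z$ preserves $\ell$ and $\xi$, hence $\Sigma$, so $\sigma$ is $\Z$-equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The product.}
By Theorem~\ref{thm:base}, $\fa$ has an orthonormal basis of the form $\nabla t_1,\dots,\nabla t_d$, with $t=(t_1,\dots,t_d)$ invariant under $\Z$.
Set $K:=t^{-1}(0)\subseteq P$.
The flows of these fields are complete, commuting and isometric, and they translate $t$.
They therefore give an isometry $P=\R^d\times K$. In particular, $K$ is connected.

Consider the diffeomorphism
\[
\N\times\R^d\times K\longrightarrow M,\qquad(\nu,t,b)\longmapsto\nu\cdot\sigma(t,b).
\]
Since $\sigma$ is horizontal, the metric of $M$ pulls back to $h_{\sigma(t,b)}+dt^2+\mathrm{g}_K$, where the first term is a left-invariant metric on $\N$.
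That term does not depend on $b$, by \eqref{eq:killing} and Theorem~\ref{thm:base}.
Hence $M=H\times K$ is a Riemannian product, with $H:=\N\times\R^d$ simply connected.
The $\Ss^o$-orbits in $P$ are the sets $\R^d\times\{b\}$, so those in $M$ are the sets $H\times\{b\}$.

\emph{The $\G$-action.}
The group $\Z$ commutes with $\N$ and with $\sigma$, and it preserves $t$.
So it preserves each slice $\{p\}\times K$.
It acts cocompactly there, because the quotient is $(M/\Ss^o)/\Z=M/\Ss$.
Each slice is totally geodesic and satisfies $\ric=-\mathrm{g}$.
For $\xi\in\fg$, the component of $\xi$ tangent to a slice is thus a $\Z$-invariant Killing field of the slice, and it vanishes by Lemma~\ref{lem:bochner}.

Since $\G$ is connected and contains $\Ss^o$, its orbits are exactly the sets $H\times\{b\}$.
Therefore $K=M/\G$ is compact.
Each $g\in\G$ preserves every $H\times\{b\}$ and permutes the leaves $\{p\}\times K$ of the orthogonal foliation.
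Thus $g\cdot(p,b)=(g\cdot p,b)$ for a transitive isometric action of $\G$ on $H$.

\emph{The solvable subgroup.}
Choose a subspace $\fs_1$ with $\fn\subseteq\fs_1\subseteq\fs$ such that $\fs_1/\fn\to\fa$ is an isomorphism.
It is a subalgebra, because $[\fs,\fs]\subseteq\fn$.
Let $\Ss_1$ be the corresponding connected solvable subgroup.
Evaluation $\fs_1\to T_pH$ is an isomorphism for every $p\in H$, so $\Ss_1$ acts transitively on $H$ with discrete isotropy.
As $H$ is simply connected, the orbit map $\Ss_1\to H$ is a diffeomorphism.
If a sequence $s_j\in\Ss_1$ converges in $\G$, then $s_j\cdot p$ converges in $H$, and so $s_j$ converges in $\Ss_1$.
Hence $\Ss_1$ is closed.
\end{proof}

\appendix

\section{The optimal filtration of a nilpotent Lie algebra}\label{app:filtration}

Let $\fn$ be a real nilpotent Lie algebra of dimension $n$.
A basis $U_1,\dots,U_n$ and real \emph{weights} $e_1,\dots,e_n$ define a \emph{filtration}
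\[
\fn^r:=\mathrm{span}\{U_i:e_i\geq r\},\qquad r\in\R.
\]
A basis from which a filtration arises in this way is \emph{adapted} to it.
The filtration determines the weights up to order.
We call it a \emph{Lie filtration} if $[\fn^r,\fn^{r'}]\subseteq\fn^{r+r'}$ for all $r,r'$.
In terms of the structure constants of any adapted basis, this means that
\begin{equation}\label{eq:cone}
\mu_{ij}^k\neq0\quad\Longrightarrow\quad e_k\geq e_i+e_j.
\end{equation}

The next result restates properties of Lauret's endomorphism $\beta^+$, whose eigenvalues are the $e_i$; see \cite[Section~2]{Lau10} and \cite[Section~3]{BL25}.
The construction is Kempf's \cite{Kem78}.
We derive all three properties from the first-order condition at a minimum.

\begin{prop}\label{prop:filtration}
There is a Lie filtration of $\fn$, preserved by all automorphisms, such that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
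\item $e_i>0$ for all $i$;
\item $\sum_ie_i^2=\sum_ie_i$;
\item $\int_0^\infty\log|\det(\varphi|_{\fn^r})|\,dr=\log|\det\varphi|$ for every automorphism $\varphi$ of $\fn$.
\end{enumerate}
\end{prop}

\begin{proof}
We minimize $J:=\sum_i(e_i-1)^2$ over all Lie filtrations.
For a fixed basis, \eqref{eq:cone} defines a closed convex cone of weight vectors in $\R^n$.
This cone depends only on which structure constants vanish.
So only finitely many cones occur, and the minimum is attained.
Any two filtrations of a vector space have a common adapted basis, by the Bruhat decomposition of $\mathsf{GL}_n(\R)$.
Since $J$ is strictly convex on the cone of that basis, the minimizer is unique.
It is therefore preserved by all automorphisms. In particular, each $\fn^r$ is an ideal.

Given a basis adapted to the minimizer, call $c\in\R^n$ \emph{admissible} if
\[
c_k\geq c_i+c_j\qquad\text{whenever }\mu_{ij}^k\neq0\text{ and }e_k=e_i+e_j.
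\]
Then $e+\varepsilon c$ satisfies \eqref{eq:cone} for small $\varepsilon>0$, and minimality gives
\begin{equation}\label{eq:variation}
\sum_i(e_i-1)\,c_i\geq0.
\end{equation}

(i) Suppose that the smallest weight, say $e_1$, satisfies $e_1\leq0$.
The proper ideal $\fn^{>e_1}:=\bigcup_{r>e_1}\fn^r$ has a nonzero nilpotent quotient, so it lies in a hyperplane $\fm$ containing $[\fn,\fn]$.
Choose $U_1\notin\fm$. This vector has weight $e_1$.
Filter $\fm$ by $\fm^r:=\fm\cap\fn^r$, and form the graded Lie algebra $\gr\fm=\bigoplus_r\fm^r/\fm^{>r}$.
Since the $\fm^r$ are ideals of $\fn$, the map $\ad U_1$ induces a nilpotent derivation $D$ of $\gr\fm$ preserving each summand.

Choose a Jordan basis for $D$ in each summand, and lift these vectors to $U_2,\dots,U_n\in\fm$.
Together with $U_1$ they form an adapted basis of $\fn$.
Set $c_1:=2$, and along each Jordan chain $y,Dy,\dots,D^qy$ let $c$ take the values $-q,-q+2,\dots,q$.
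We check that $c$ is admissible. Since $\mu_{ij}^1=0$, there are two cases.

\begin{itemize}
\item Let $i,j,k\geq2$.
The chains make $\gr\fm$ a representation of $\mathfrak{sl}_2(\R)$, with raising operator $D$ and weights $c_2,\dots,c_n$.
The bracket of $\gr\fm$ is a tensor annihilated by $D$.
It is therefore a sum of highest weight vectors, and these have non-negative weight.
Its components are the $\mu_{ij}^k$ with $e_k=e_i+e_j$, and such a component has weight $c_k-c_i-c_j$.
So $c_k\geq c_i+c_j$ whenever the component is nonzero.

\item Let $\mu_{1j}^k\neq0$ and $e_k=e_1+e_j$.
We have $e_k\geq e_j$ because $\fn^{e_j}$ is an ideal, and $e_k\leq e_j$ because $e_1\leq0$.
Thus $e_k=e_j$, so $U_k$ is the successor of $U_j$ in a chain, and $c_k=c_j+2=c_1+c_j$.
\end{itemize}

Along each chain $e$ is constant and $c$ sums to zero.
Hence $\sum_i(e_i-1)c_i=2(e_1-1)<0$, which contradicts \eqref{eq:variation}.

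(ii) Apply \eqref{eq:variation} to $c=\pm e$.

(iii) For $a\in\R$, let $\fn_a\subseteq\fn$ be the real subspace whose complexification is the sum of the generalized eigenspaces of $\varphi$ with eigenvalues of modulus $\exp(a)$.
Then $[\fn_a,\fn_b]\subseteq\fn_{a+b}$.
Each $\fn^r$ is $\varphi$-invariant, so it is the sum of its intersections with the $\fn_a$.
Hence there is an adapted basis with $U_i\in\fn_{c_i}$ for some $c\in\R^n$.
Both $c$ and $-c$ are admissible, so $\sum_ie_ic_i=\sum_ic_i$.
Using (i), we conclude that
\[
\int_0^\infty\log|\det(\varphi|_{\fn^r})|\,dr=\int_0^\infty\sum_{i:\,e_i\geq r}c_i\,dr=\sum_ie_ic_i=\sum_ic_i=\log|\det\varphi|.\qedhere
\]
\end{proof}

\section*{Notation index}

\begin{description}
\item[$\Z$, $\Ss$, $\N$] The center of $\G$, the cocompact solvable subgroup and its nilradical (Proposition~\ref{prop:groups}).
\item[$P$, $Q$] The quotient $M/\N$ and the closed manifold $P/\Lambda$.
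\item[$L$, $\mathrm{A}$, $\tau$, $T$] The tensors of the submersion $M\to P$ that appear in \eqref{eq:vertical}.
\item[$h$, $\mu$] The orbit metric and the Lie bracket, as tensors over $\fn$.
\item[$\ell_\fm$, $\Pi_\fm$, $\ell$] The logarithmic volume of $\fm$, the orthogonal projection onto $\fm$, and $\ell_\fn$.
\item[$\rho$, $f$, $m$] The stationary density, $\ell-\log\rho$, and $\rho\,\mathrm{vol}_Q$ (Subsection~\ref{subsec:inequality}).
\item[$\fa$] The Killing fields on $P$ induced by $\fs$.
\end{description}

\end{document}
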